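\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\actdim}{actdim}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\cone}{cone}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\II}{\mathcal I}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\EE}{\mathcal E}
\newcommand{\MM}{\mathcal M}

\title{The action dimension of Torelli groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

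\begin{document}

\begin{abstract}
We prove that the Torelli group of a closed surface of genus $g\geq 2$ acts properly on a contractible manifold of dimension $4g-6$, and on none of smaller dimension. With one marked point or one boundary component the corresponding numbers are $4g-4$ and $4g-3$.

The manifold is built by induction on the genus. On the way we use a poset of pairs of disjoint multicurves to show that, up to homotopy, Torelli space is obtained from the link of its separating degenerations by attaching cells of dimension at most $2g-3$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
The \emph{action dimension} $\actdim G$ of a discrete group $G$ is the least dimension of a contractible manifold on which $G$ acts properly discontinuously. For a torsion-free group it is the least dimension of a manifold that is a $K(G,1)$. Bestvina, Kapovich and Kleiner \cite{BKK} bounded it from below by means of van Kampen's embedding obstruction. It has since been determined for lattices in semisimple Lie groups \cite{BF}, mapping class groups \cite{Des}, many right-angled Artin groups \cite{ADOS}, and aspherical complements of hyperplane arrangements \cite{DLS}. For lattices and mapping class groups the classical manifold, namely the symmetric space or Teichm\"uller space, is optimal.

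The \emph{Torelli group} $\II_g$ consists of the mapping classes of a closed oriented surface of genus $g$ that act trivially on homology. It acts freely on Teichm\"uller space, which has dimension $6g-6$. Mess \cite{Mess} proved that $\II_2$ is free of infinite rank, so $\actdim\II_2=2$. Bestvina, Bux and Margalit \cite{BBM} proved that $\II_g$ has cohomological dimension $3g-5$. Together with Stallings' thickening of complexes \cite{Sta} this gives
\[
3g-5\leq\actdim\II_g\leq 6g-10 .
\]
To our knowledge, the value has not been determined for any $g\geq3$.

\subsection{Subject and results of this paper}
We determine it in every genus.
\begin{itemize}
\item For all $g\geq2$ we have $\actdim\II_g=4g-6$ (Theorem \ref{thm:main}). In particular, Torelli space has the homotopy type of a manifold whose dimension is smaller than its own by $2g$.
\item The Torelli groups of a surface with one marked point and with one boundary component have action dimension $4g-4$ and $4g-3$, respectively (Theorem \ref{thm:marked}).
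\end{itemize}
A manifold of dimension $4g-6$ cannot be obtained by general position from a complex of dimension $3g-5$ once $g\geq 3$. We show that all cells above the middle dimension can be confined to a neighbourhood of the curves with a separating node, where a manifold is available by induction.
\begin{itemize}
\item Relative to the complex of separating curves, $\II_g$ has cohomological dimension at most $2g-3$ (Theorem \ref{thm:rel}).
\end{itemize}

The proof of the last statement iterates the complex of cycles of \cite{BBM}. Its cells are grouped by homology classes, as in work of Gaifullin \cite{Gai}. Studying Torelli space through curves of compact type follows Mess \cite{Mess} and Hain \cite{Hain}. The lower bound applies the method of \cite{BKK} to an enlargement of Mess' unit tangent bundle subgroups \cite{Mess2}.

\subsection{Structure of the paper}
Section \ref{sec:spaces} fixes notation and recalls the facts that we use. The relative dimension is bounded in Section \ref{sec:model} and the manifold is constructed in Section \ref{sec:manifold}. Section \ref{sec:actdim} shows that it is optimal, and Section \ref{sec:marked} treats a marked point and a boundary component. General topological tools are collected in Appendix \ref{app}.

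\section{Torelli spaces}\label{sec:spaces}

Fix a closed oriented surface $\Sigma$ of genus $g\geq2$, and write $H=H_1(\Sigma;\Z)$ and $\II=\II_g$. A \emph{multicurve} is a possibly empty set of isotopy classes of disjoint, essential, non-peripheral simple closed curves. We use three known results.
\begin{itemize}
\item[(T1)] The group $\II$ is torsion-free. An element of $\II$ that preserves a multicurve preserves each of its components with its orientation, and each component of the complement \cite[Chapter 1]{Iva}.
\item[(T2)] A multitwist $\prod T_c^{k_c}$ lies in $\II$ if and only if $\sum_{[c]=\pm a}k_c=0$ for every nonzero $a\in H$ \cite{Vau}.
\item[(T3)] The group $\II_2$ is freely generated by twists about separating curves, one for each splitting of $H$ into two orthogonal summands of rank $2$ \cite{Mess}.
\end{itemize}

Let $K\subseteq H$ be a unimodular symplectic sublattice of rank $2h>0$. We call $h$ its \emph{genus}. The \emph{Torelli space} $W_K$ parametrizes smooth complex curves $C$ of genus $h$ with a symplectic isomorphism $H_1(C;\Z)\cong K$. For $h\geq2$, allowing stable curves of compact type gives a complex manifold $X_K\supseteq W_K$ of complex dimension $3h-3$; see \cite{Hain}. For $h=1$ we let $X_K=W_K$, the upper half plane. The usual description of the Deligne--Mumford boundary gives the following.
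\begin{itemize}
\item[(X1)] The complement $X_K\setminus W_K$ is a locally finite divisor with normal crossings. It has one smooth component $D_s$ for each unordered splitting $s$ of $K$ into nonzero orthogonal summands $K_1,K_2$. Cutting at the corresponding node, forgetting it and stabilizing defines a holomorphic map $p_s\colon D_s\to X_{K_1}\times X_{K_2}$.
\item[(X2)] On a stratum of this divisor, the homology lattices $K_v$ of the irreducible components $C_v$ of positive genus are constant, and $K=\bigoplus K_v$. The map $C\mapsto(C_v)_v$ makes the stratum a smooth fibre bundle over $\prod W_{K_v}$. The fibre records the positions of the nodes.
\end{itemize}
Let $\widehat X_K$ be the real oriented blow-up of $X_K$ along the $D_s$. This is a manifold with corners whose interior is $W_K$.

\begin{remark}\label{rem:harvey}
Harvey's bordification of Teichm\"uller space \cite{Har} is a contractible manifold with corners. Its faces are contractible and are indexed by the simplices of the curve complex. Let $\DD$ be a full subcomplex of the curve complex, invariant under a torsion-free group $G$ of mapping classes. Delete the closed faces of the curves not in $\DD$, and let $\widehat U$ be the quotient of the rest by $G$. The nerve theorem gives, for every $G$-module $V$,
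\[
H^*(\widehat U,\partial\widehat U;V)\cong H^*_G(\cone\DD,\DD;V).
\]
If $G=\II$ and $\DD$ is the complex $\mathcal S$ of separating curves, then $\widehat U=\widehat X_H$. If $G$ is the pure mapping class group of a sphere with $n$ punctures, then $\widehat U$ is obtained from $\overline{\MM}_{0,n}$ by deleting the boundary divisors of the curves not in $\DD$ and taking the real oriented blow-up along the others.
\end{remark}

\begin{example}\label{ex:two}
Let $K$ have genus $2$. The divisors $D_s$ are disjoint and contractible, so $\partial\widehat X_K$ is homotopy equivalent to a disjoint union of circles, one for each splitting. By (T3), suitable conjugates of these circles form a free basis of $\pi_1(W_K)$. Hence $\widehat X_K$ is obtained from its boundary, up to homotopy, by adding one vertex and countably many edges.
\end{example}

\section{A combinatorial model for Torelli space relative to its boundary}\label{sec:model}

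We now extend Example \ref{ex:two} to higher genus. Posets are identified with their order complexes. The dimension $\cd_G(P,Q)$ of a pair of $G$-complexes is defined in Appendix \ref{app}.

\begin{definition}
Let $A$ be a finite set of nonzero elements of $H$, taken up to sign. Let $\PP_A$ be the poset, under inclusion, of all multicurves whose set of nonzero homology classes is exactly $A$. Let $\QQ_A\subseteq\PP_A$ consist of those that have a separating component.
\end{definition}

The group $\II$ acts on both posets, and $(\PP_\emptyset,\QQ_\emptyset)\cong(\cone\mathcal S,\mathcal S)$. If $\PP_A$ is nonempty then $A$ spans an isotropic subspace, so $\rk A\leq g$. We will argue by descending induction on $\rk A$. When $\rk A=g$, all complementary components are planar, and we begin with these.

\begin{lemma}\label{lem:planar}
Let $\mu\in\PP_A\setminus\QQ_A$, and let $Y$ be a planar component of $\Sigma\setminus\mu$ with $n$ punctures. Let $\DD_Y$ be the complex of curves in $Y$ whose class in $H$ lies in $A\cup\{0\}$. Then
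\[
\cd_{\PMod(Y)}(\cone\DD_Y,\DD_Y)\leq n-3 .
\]
\end{lemma}

\begin{proof}
We may assume $n\geq4$. In the dual graph of $\mu$, replace the vertex $Y$ by $n$ leaves, one for each puncture, and call the result $\Gamma$. A \emph{block} is the set of leaves in a component of $\Gamma$. Every block has at least two elements, because no component of $\mu$ separates.

Call a partition $I|J$ of a set of leaves \emph{linked} if $\Gamma$ contains two edge-disjoint paths from $I$ to $J$. Such paths have four distinct ends. Hence a partition is linked if and only if it restricts to a linked partition $ij|kl$ of four leaves.

Let $c$ be a curve in $Y$ that induces the partition $I|J$ of the punctures. Then $c$ separates $\Sigma$ if and only if there is no path from $I$ to $J$. If $c$ does not separate, it is homologous up to sign to $e\in\mu$ if and only if $c\cup e$ separates, that is, if and only if every path from $I$ to $J$ uses the edge $e$. By Menger's theorem, $c\in\DD_Y$ if and only if $I|J$ is not linked.

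Let $U\subseteq\overline{\MM}_{0,n}$ be the complement of the boundary divisors of the linked partitions. For each set $q$ of four leaves that has a linked partition, let $E_q$ be the affine curve obtained from $\overline{\MM}_{0,q}\cong\mathbb P^1$ by deleting the points of its linked partitions. Then $U$ is the full preimage of $\prod E_q$ under the product of the cross-ratio maps. We obtain a proper morphism
\[
\phi\colon U\to\textstyle\prod_q E_q .
\]

We claim that $\phi$ has finite fibres on $\MM_{0,n}$. The product includes every $q$ made of two leaves from each of two blocks. It also includes every $q$ inside one block, since two paths of least total length that pair up $q$ are edge-disjoint. There are two cases.

If some block has at least three elements, place three of them at $0,1,\infty$. Then $\phi$ determines the other points of that block. For $z\neq w$ in another block it determines $z/w$ and $(z-1)/(w-1)$, and these determine $z$ and $w$.

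If all blocks are pairs, place the first at $0,\infty$ and the second at $1,\lambda$. Then $\phi$ determines $\lambda$. For any further pair $z,w$ it determines $\alpha=z/w$ and
\[
\frac{(\alpha w-1)(w-\lambda)}{(\alpha w-\lambda)(w-1)} .
\]
This is a nonconstant function of $w$ because $\alpha\neq1\neq\lambda$. The claim follows.

Let $V$ be a local system on $\MM_{0,n}$ and let $j\colon\MM_{0,n}\to U$ be the inclusion. By Remark \ref{rem:harvey}, we must show that $H^k(U,j_!V)=0$ for $k>n-3$. By proper base change and the claim, $R\phi_*j_!V$ is the single sheaf $(\phi j)_!V$ on the affine variety $\phi(U)$, which has dimension $n-3$. This sheaf is locally constant on the strata of a finite algebraic stratification over which $\phi j$ is a finite covering. Artin's vanishing theorem says that a sheaf on a complex affine variety that is locally constant on the strata of such a stratification has no cohomology above the dimension of the variety. No finiteness of the stalks is needed; see \cite[\S1]{Nori}. This proves the lemma.
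\end{proof}

\begin{lemma}\label{lem:base}
If $\rk A=g$, then $\cd_\II(\PP_A,\QQ_A)\leq 3g-3-|A|$.
\end{lemma}

\begin{proof}
A chain in $\PP_A$ lies outside $\QQ_A$ exactly when its least element $\mu$ does. Filter the relative chain complex by $|\mu|$. The quotients are direct sums of the chain complexes of the pairs $(\cone\DD_\mu,\DD_\mu)$, where $\DD_\mu$ is the join of the complexes $\DD_Y$ over the components $Y$ of $\Sigma\setminus\mu$. By Shapiro's lemma it suffices to bound the dimension of each pair over the stabilizer $\II_\mu$.

By (T1) there is a homomorphism $\II_\mu\to\prod_Y\PMod(Y)$. Its kernel consists of multitwists, so it acts trivially on $\DD_\mu$. By (T2) it is free abelian of rank $|\mu|-|A|$. If $Y$ has $n_Y$ punctures, then $\sum_Y(n_Y-3)=3g-3-|\mu|$. Lemmas \ref{lem:planar} and \ref{lem:cd} now give
\[
\cd_{\II_\mu}(\cone\DD_\mu,\DD_\mu)\leq(|\mu|-|A|)+(3g-3-|\mu|).\qedhere
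\]
\end{proof}

Now suppose that $\PP_A\neq\emptyset$ and $\rk A<g$. Let $L$ be the real span of $A$, and choose $x\in H\cap L^\perp$ with $x\notin L$. For a finite set $B\subseteq H\cap L^\perp$ put
\[
\Pi_B=\Big\{w\in\R_{\geq0}^B\ \Big|\ \sum_{b\in B}w_b\,b\equiv x \pmod L\Big\}.
\]

\begin{definition}
Let $\HH$ be the poset of all $B$ with $|B|\leq 3g-3$ for which $\Pi_B$ is compact and has a point with all coordinates positive. For $\mu\in\PP_A$, let $\BB_\mu$ be the poset of oriented multicurves $\nu$ in $\Sigma\setminus\mu$ whose set $B(\nu)$ of homology classes belongs to $\HH$. Define
\[
\EE=\{(\mu,\nu)\mid\mu\in\PP_A,\ \nu\in\BB_\mu\},\qquad
\EE'=\{(\mu,\nu)\in\EE\mid\mu\in\QQ_A\},
\]
ordered by inclusion in both entries.
\end{definition}

\begin{remark}\label{rem:H}
The faces of $\Pi_B$ are the $\Pi_{B'}$ with $B'\subseteq B$ in $\HH$, so $\HH$ is the face poset of a polytopal complex. Compactness of $\Pi_B$ means that no nontrivial nonnegative combination of $B$ lies in $L$. In particular, $B$ contains no element of $L$ and no two opposite elements. Therefore $\rk(A\cup B)>\rk A$ and
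\begin{equation}\label{eq:dim}
|A\cup B|-\rk(A\cup B)=|A|-\rk A+\dim\Pi_B .
\end{equation}
\end{remark}

\begin{lemma}\label{lem:cycles}
Each $\BB_\mu$ is contractible.
\end{lemma}

\begin{proof}
Let $\overline Y$ be the closed surface obtained by filling in the punctures of a component $Y$ of $\Sigma\setminus\mu$. Then $L^\perp/L=\bigoplus_YH_1(\overline Y;\R)$, and $x$ has rational components $x_Y$. Let $\BB(Y)$ be the polytopal complex of positively weighted oriented multicurves in $Y$ that represent $x_Y$ in $\overline Y$, and whose components have no nontrivial nonnegative combination that vanishes in $H_1(\overline Y;\R)$. The poset $\BB_\mu$ is the face poset of $\prod_Y\BB(Y)$.

If $x_Y=0$, or if $Y$ is a torus with one puncture, then $\BB(Y)$ is a point. If $x_Y\neq0$ and $Y$ is closed of genus at least $2$, it is the complex of cycles, which is contractible by \cite{BBM}.

In the remaining cases we forget a puncture, obtaining a hyperbolic surface $Y'$. The conditions that define $\BB(Y)$ involve only homology classes in $\overline Y$. Hence there is a map $\BB(Y)\to\BB(Y')$, which takes cells affinely onto cells and has the same fibres as the forgetful map of weighted multicurves. By \cite[\S7]{KLS}, the fibre of the latter over a weighted multicurve is the tree dual to its lift to the universal cover of $Y'$. Thus $\BB(Y)\simeq\BB(Y')$, and we conclude by induction.
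\end{proof}

\begin{proposition}\label{prop:bound}
For every $A$ we have $\cd_\II(\PP_A,\QQ_A)\leq 2g-3-|A|+\rk A$.
\end{proposition}

\begin{proof}
We may assume $\PP_A\neq\emptyset$. The case $\rk A=g$ is Lemma \ref{lem:base}, so let $\rk A<g$. We describe $\EE$ in two ways.

First, it is the total poset of the diagram $\mu\mapsto\BB_\mu$ on $\PP_A$. By Lemmas \ref{lem:cycles} and \ref{lem:diagram}(i), the equivariant projections $\EE\to\PP_A$ and $\EE'\to\QQ_A$ are homotopy equivalences. Hence $\cd_\II(\PP_A,\QQ_A)=\cd_\II(\EE,\EE')$.

Second, by Remark \ref{rem:H}, the rule $(\mu,\nu)\mapsto\mu\cup\nu$ identifies the pairs with $B(\nu)=B$ with the elements of $\PP_{A\cup B}$. So $(\EE,\EE')$ is the total poset of the diagram $B\mapsto(\PP_{A\cup B},\QQ_{A\cup B})$ on $\HH$, whose maps delete curves. The group $\II$ acts trivially on $\HH$. By Lemma \ref{lem:diagram}(ii) and induction,
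\[
\cd_\II(\EE,\EE')\leq\max_{B\in\HH}\big(\dim\Pi_B+2g-3-|A\cup B|+\rk(A\cup B)\big).
\]
By \eqref{eq:dim}, every term on the right equals $2g-3-|A|+\rk A$.
\end{proof}

\begin{theorem}\label{thm:rel}
We have $\cd_\II(\cone\mathcal S,\mathcal S)\leq2g-3$. Up to homotopy, $\widehat X_H$ is obtained from $\partial\widehat X_H$ by attaching countably many cells of dimension at most $2g-3$.
\end{theorem}

\begin{proof}
The first statement is Proposition \ref{prop:bound} for $A=\emptyset$. The second follows from Remark \ref{rem:harvey} and Lemma \ref{lem:wall} if $g\geq3$, and is Example \ref{ex:two} if $g=2$.
\end{proof}

\section{A manifold model}\label{sec:manifold}

We cut out our manifold by $2g$ real equations that are additive under separating degenerations. Auxiliary coordinates, with equally many extra equations, give room to embed it. Write $K_\R=K\otimes\R$. For a splitting $s$ of $K$ into $K_1,K_2$, we extend $p_s$ in the obvious way to
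\[
p_s\colon D_s\times K_\R^m\to\big(X_{K_1}\times(K_1)_\R^m\big)\times\big(X_{K_2}\times(K_2)_\R^m\big).
\]

\begin{definition}
A \emph{system of slices up to genus $h$} consists of an integer $m\geq 0$ and, for every unimodular $K\subseteq H$ of genus at most $h$, a smooth submersion $F_K$ from an open subset of $X_K\times K_\R^m$ to $K_\R^{m+1}$. The zero sets $N_K=F_K^{-1}(0)$ must satisfy two conditions.
\begin{itemize}
\item[(S1)] For every splitting $s$ of $K$ into $K_1,K_2$, the part of $N_K$ over $D_s$ is $p_s^{-1}(N_{K_1}\times N_{K_2})$. On a neighbourhood of this set in $D_s\times K_\R^m$ we have $F_K=(F_{K_1}\oplus F_{K_2})\circ p_s$.
\item[(S2)] The part $N_K^\circ$ of $N_K$ over $W_K$ projects to $W_K$ by a homotopy equivalence.
\end{itemize}
\end{definition}

\begin{remark}\label{rem:stab}
We may increase $m$ by replacing each $F_K$ with $F_K\times\mathrm{id}$. If $K$ has genus $h\geq2$, then $\dim N_K=(6h-6)-2h=4h-6$.
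\end{remark}

\begin{proposition}\label{prop:slices}
There is a system of slices up to genus $g$.
\end{proposition}

\begin{proof}
In genus $1$ let $F_K$ be any diffeomorphism $X_K\times K_\R^m\to K_\R^{m+1}$. Suppose that a system up to genus $h-1$ is given, and let $K$ have genus $h\geq2$. Put $n=2h-3$.

\smallskip
\emph{Step 1: a neighbourhood of the divisor.}
For each splitting $s$, the map $G_s=(F_{K_1}\oplus F_{K_2})\circ p_s$ is defined on an open subset of $D_s\times K_\R^m$. Let $Z$ be the set of points $(C,z)$ with $C$ singular and $(C_v,z_v)\in N^\circ_{K_v}$ for all components $C_v$ of positive genus. Here $z_v$ is the component of $z$ in $(K_v)_\R^m$. Repeated use of (S1) shows that $G_s^{-1}(0)$ is the part of $Z$ over $D_s$.

Two nodes with splittings $s,s'$ cut a curve into three parts, each of positive genus by stability. Let $K_1,K_2,K_3$ be their lattices. By (S1), near $Z$ both $G_s$ and $G_{s'}$ restrict over $D_s\cap D_{s'}$ to the pullback of $F_{K_1}\oplus F_{K_2}\oplus F_{K_3}$.

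Smooth functions on coordinate hyperplanes that agree on the intersections have a common smooth extension, given by inclusion and exclusion. So each point of $Z$ has a neighbourhood on which the $G_s$ are defined and have a common extension. A partition of unity gives a map $F$ on a neighbourhood of $Z$ in $X_K\times K_\R^m$ that restricts to each $G_s$.

Over a stratum of the divisor, $F$ equals $\bigoplus_vF_{K_v}(C_v,z_v)$ near $Z$. By (X2), this restriction is a submersion. After shrinking its domain, $F$ is therefore a submersion, $N'=F^{-1}(0)$ is a $2n$-manifold, and the projection $f\colon N'\to X_K$ is transverse to all strata. The preimage of the divisor is $Z$. The differential of $F$ trivializes the normal bundle of $N'$, and so gives a stable isomorphism $TN'\cong f^*TX_K$.

\smallskip
\emph{Step 2: attaching handles.}
By transversality, $\widehat N'=N'\times_{X_K}\widehat X_K$ is a manifold with corners. An open boundary face of $\widehat X_K$ is a torus bundle over a stratum, hence a fibre bundle over $\prod W_{K_v}$. Its preimage in $\widehat N'$ is the pullback of this bundle to $\prod N^\circ_{K_v}$. By (S2), the map between the two is a homotopy equivalence.

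The same holds for the closed faces, which are homotopy equivalent to their interiors. The closed faces of codimension one cover the boundary and their intersections are again closed faces. Hence $\partial\widehat N'\to\partial\widehat X_K$ is a homotopy equivalence.

Choose a closed collar of $\partial\widehat N'$ whose inner boundary $T$ is smooth. Its image in $N'$ is a closed neighbourhood $N_0$ of $Z$ with boundary $T$. By Theorem \ref{thm:rel} in genus $h$, the space $W_K$ is obtained from $T$, up to homotopy, by attaching countably many cells of dimension at most $n$.

Glue to $N_0$ along $T$ the manifold given by Lemma \ref{lem:handles}. The result is a smooth $2n$-manifold $N\supseteq N_0$ without boundary. The map $f|_{N_0}$ extends to a smooth map $f\colon N\to X_K$ that restricts to a homotopy equivalence $N\setminus Z\to W_K$. The stable isomorphism $TN_0\cong f^*TX_K$ extends over $N$ as well.

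\smallskip
\emph{Step 3: writing $N$ as a zero set.}
Extend the coordinate $z\colon N_0\to K_\R^m$ smoothly to $N$. Choose an embedding $\iota\colon N\to\R^{4n+1}$ and a smooth function $\chi\colon N\to[0,1]$ that is $0$ near $Z$ and $1$ outside the interior of $N_0$. For large $m'$, depending only on $m$ and $h$, consider
\[
e=(f,z,\chi,\chi\iota,0)\colon N\to X_K\times K_\R^{m'} .
\]
It is an embedding on $\{\chi<1\}$ and on $\{\chi>0\}$. These sets are preimages of open sets under $e$, so $e$ is an embedding. Near $Z$ it is the original inclusion.

The stable isomorphism of Step 2 gives a stable trivialization of the normal bundle of $e$. Near $Z$ it is the one given by $d(F\times\mathrm{id})$. The rank of the normal bundle exceeds $\dim N$, so there is an actual trivialization that agrees with $d(F\times\mathrm{id})$ near $Z$.

A tubular neighbourhood now gives a map to $K_\R^{m'+1}$ that vanishes exactly on $e(N)$ and induces this trivialization. Patch it to $F\times\mathrm{id}$ near $Z$ by a partition of unity. Where both maps are used they vanish on $e(N)$ and have the same differential along it. So on a small neighbourhood of $e(N)$ the result is a submersion $F_K$ with zero set $e(N)$. It satisfies (S1) by Step 1 and (S2) by Step 2. Remark \ref{rem:stab} lets us replace $m$ by $m'$ in lower genus, which completes the induction.
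\end{proof}

\begin{theorem}\label{thm:upper}
There is a smooth manifold of dimension $4g-6$ that is a $K(\II_g,1)$.
\end{theorem}

\begin{proof}
Take $N_H^\circ$ from Proposition \ref{prop:slices}. It is homotopy equivalent to $W_H$.
\end{proof}

\section{The action dimension}\label{sec:actdim}

For the lower bound we use the \emph{$n$-wide} homomorphisms of Definition \ref{def:wide}. We start with the map that supplies the extra dimension at each step. Let $\R^k\vee[0,\infty)$ be $\R^k$ with a ray attached at the origin. Define a continuous map $\beta\colon\R^k\times\R\to\R^k\vee[0,\infty)$ by
\[
\beta(v,t)=
\begin{cases}
v & \text{if } t\leq0,\\
(1-t/|v|)\,v & \text{if } 0<t\leq|v|,\\
t-|v|\ \text{ on the ray} & \text{if } t\geq|v|.
\end{cases}
\]

Choose surfaces $\Sigma_h$ of genus $h$ with nonseparating annuli $R_h\subset\Sigma_h$ as follows. We obtain $\Sigma_{h+1}$ from $\Sigma_h$ by replacing a disc in $R_h$ with a one-holed torus, and we take $R_{h+1}$ inside this torus. Let $\delta$ be the boundary of the torus. The part of $\Sigma_{h+1}$ that replaces $R_h$, with $R_{h+1}$ removed, is a four-holed sphere. Choose in it a curve $\delta'\neq\delta$ that separates $\partial R_h$ from $\partial R_{h+1}$. Then $\delta'$ separates $\Sigma_{h+1}$ and intersects $\delta$.

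Let $\Lambda_h$ be the group of mapping classes of $\Sigma_h$ relative to $R_h$ whose image in $\Mod(\Sigma_h)$ lies in $\II_h$. There is a natural map $\Lambda_h\to\Lambda_{h+1}$, and its image commutes with $\tau=T_{\delta'}\in\Lambda_{h+1}$.

For $h\geq2$ let $M_h$ be the bundle of tangent directions of $\Sigma_h$, based over the disc. Pushing the disc gives a homomorphism $\pi_1M_h\to\Lambda_{h+1}$ whose composite to $\II_{h+1}$ is injective \cite[Chapters 3 and 4]{FM}. Identify $\widetilde M_h=\mathbb H^2\times\R$ with $\R^3$, using exponential coordinates on $\mathbb H^2$. For $h=1$ let $M_1$ be a circle whose generator maps to $T_\delta$, so that $\widetilde M_1=\R$.

Let $\Phi_h=M_h\vee S^1$ and send the generator of the new circle to $\tau$. We regard $\beta$ as a map to $\widetilde\Phi_h$, with the ray covering this circle. Let $d$ be the coarse distance on $\widetilde\Phi_h$ defined by $\pi_1\Phi_h\to\II_{h+1}$.

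\begin{lemma}\label{lem:umbrella}
We have $d(\beta(y),\beta(-y))\to\infty$ as $y\to\infty$.
\end{lemma}

\begin{proof}
Suppose that the distance is bounded along a sequence $y=(v,t)\to\infty$. By symmetry we may take $t\geq0$, so $\beta(-y)=-v$. Since $\pi_1M_h$ injects, points that are far apart in $\widetilde M_h$ are far apart for $d$. After passing to a subsequence there are two cases.

If $t\leq|v|$, then $v\to\infty$ and $\beta(y)=\lambda v$ with $0\leq\lambda\leq1$. The points $-v$ and $\lambda v$ are far apart in $\widetilde M_h$. This is clear for $h=1$. For $h\geq2$, either their projections to $\mathbb H^2$ are far apart, or these stay bounded and the fibre coordinates are far apart. This is a contradiction.

If $t\geq|v|$, then $\beta(y)$ lies on the ray. The image $\pi$ of $\pi_1M_h$ in $\II_{h+1}$ fixes $\delta$, and no nonzero power of $\tau$ does. So the cosets $\pi\tau^j$ are distinct, and their distance from the identity tends to infinity. Therefore $t-|v|$ is bounded. Then $\beta(y)$ is bounded while $v\to\infty$, again a contradiction.
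\end{proof}

\begin{proposition}\label{prop:wide}
For every $h\geq2$ there are a compact connected ANR $B_h$ and a homomorphism $\pi_1B_h\to\Lambda_h$ whose composite to $\II_h$ is $(4h-6)$-wide.
\end{proposition}

\begin{proof}
For $h=2$ take $B_2=\Phi_1$ and apply Lemma \ref{lem:umbrella}. Suppose that $B_h$ is given, and put $n=4h-6$.

The group of diffeomorphisms of $\Sigma_h$ that fix $R_h$ pointwise has contractible components \cite{ES}. So $\pi_1B_h\to\Lambda_h$ is the monodromy of a bundle with this structure group. The group acts on $\Phi_h$, by the derivative on $M_h$ and trivially on the circle. Let $B_{h+1}\to B_h$ be the associated bundle with fibre $\Phi_h$. Then
\[
\pi_1B_{h+1}=(\pi_1M_h*\Z)\rtimes\pi_1B_h .
\]
Disc pushing is equivariant for the action of mapping classes, and $\tau$ commutes with the image of $\Lambda_h$. So the given maps of the three factors define a homomorphism $\pi_1B_{h+1}\to\Lambda_{h+1}$.

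The image of this homomorphism in $\II_{h+1}$ fixes the oriented core of $R_{h+1}$. Cutting along the core and capping with discs maps this image to $\II_h$. The resulting map kills $\pi_1\Phi_h$ and induces the given map on $\pi_1B_h$. Hence for each $r$ there is $r'$ with the following property: two points of $\widetilde B_{h+1}$ are at distance more than $r$ whenever their projections to $\widetilde B_h$ are at distance more than $r'$.

Choose $\psi\colon D^n\to\widetilde B_h$ with $d(\psi(u),\psi(-u))>r'$ on $\partial D^n$. We may assume that $\psi(0)$ is the base point. Trivializing the bundle over $D^n$ gives a $\pi_1\Phi_h$-equivariant map $\Theta\colon D^n\times\widetilde\Phi_h\to\widetilde B_{h+1}$ over $\psi$, which is the inclusion of the fibre at $0$. Since $D^n\times\Phi_h$ is compact, $d(\Theta(u,y),\Theta(0,y))$ is bounded independently of $u$ and $y$. For $\lambda>0$ define
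\[
\Psi\colon D^n\times D^4\to\widetilde B_{h+1},\qquad\Psi(u,y)=\Theta(u,\beta(\lambda y)).
\]
On $\partial D^n\times D^4$, opposite points have images at distance more than $r$ by the choice of $r'$. On $D^n\times\partial D^4$ the same holds for large $\lambda$, by Lemma \ref{lem:umbrella}. So the homomorphism to $\II_{h+1}$ is $(n+4)$-wide.
\end{proof}

\begin{theorem}\label{thm:main}
For every $g\geq2$, the Torelli group $\II_g$ has action dimension $4g-6$.
\end{theorem}

\begin{proof}
The upper bound is Theorem \ref{thm:upper}. The lower bound follows from Proposition \ref{prop:wide} and Lemma \ref{lem:BU}.
\end{proof}

\begin{remark}
The Johnson kernel is a subgroup of $\II_g$, so its action dimension is at most $4g-6$. Our lower bound uses bounding pair maps and does not apply to it. We leave its action dimension open.
\end{remark}

\section{Example: a marked point or a boundary component}\label{sec:marked}

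Let $\II_{g,*}$ and $\II_g^1$ be the Torelli groups of a surface of genus $g\geq2$ with one marked point and with one boundary component. By the Birman exact sequences \cite[Chapter 4]{FM}, they are extensions of $\II_g$ by $\pi_1\Sigma_g$ and by $\pi_1M_g$. In particular they are torsion-free.

\begin{theorem}\label{thm:marked}
We have $\actdim\II_{g,*}=4g-4$ and $\actdim\II_g^1=4g-3$.
\end{theorem}

\begin{proof}
Pull back the universal curve, respectively its bundle of vertical tangent directions, along $N_H^\circ\to W_H$. This gives aspherical manifolds of dimension $4g-4$ and $4g-3$ with the required fundamental groups.

For the lower bounds, repeat the inductive step of Proposition \ref{prop:wide} over $B_g$. Use the fibre $\Sigma_g$ or $M_g$ in place of $\Phi_g$, and the identity of $\R^2$ or $\R^3$ in place of $\beta$. The projection to $\II_g$ takes the place of cutting and capping. This gives homomorphisms that are $(4g-4)$-wide and $(4g-3)$-wide, and Lemma \ref{lem:BU} applies.
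\end{proof}

\appendix
\section{Dimension of pairs, thickenings and obstructions}\label{app}

\subsection{Cohomological dimension of pairs}
For a pair $(P,Q)$ of $G$-complexes, let $\cd_G(P,Q)$ be the supremum of all $k$ for which the Borel cohomology $H^k_G(P,Q;V)$ is nonzero for some $G$-module $V$. Equivalently, it is the least length of a complex of projective $\Z G$-modules quasi-isomorphic to $C_*(P,Q)$. It is unchanged by equivariant maps that are homotopy equivalences on both spaces.

\begin{lemma}\label{lem:cd}
\begin{itemize}
\item[(i)] If $G'\leq G$, then $\cd_{G'}(P,Q)\leq\cd_G(P,Q)$.
\item[(ii)] If a normal subgroup $\Z^r$ of $G$ acts trivially on $P$, then $\cd_G(P,Q)\leq r+\cd_{G/\Z^r}(P,Q)$.
\item[(iii)] If $G_i$ acts on $\DD_i$ and $\DD$ is the join $\DD_1*\DD_2$, then
\[
\cd_{G_1\times G_2}(\cone\DD,\DD)\leq\cd_{G_1}(\cone\DD_1,\DD_1)+\cd_{G_2}(\cone\DD_2,\DD_2).
\]
\end{itemize}
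\end{lemma}

\begin{proof}
For (i), restrict a projective complex. For (ii), use the Hochschild--Serre spectral sequence. For (iii), the relative chain complex of the join is the tensor product of those of the factors, so we may take the tensor product of two projective complexes.
\end{proof}

A \emph{diagram} on a poset $I$ is a contravariant functor $F$ from $I$ to posets. Its \emph{total poset} $\int F$ consists of the pairs $(i,a)$ with $a\in F(i)$. Here $(i',a')\leq(i,a)$ if $i'\leq i$ and $a'$ lies below the image of $a$ in $F(i')$.

\begin{lemma}\label{lem:diagram}
\begin{itemize}
\item[(i)] If every $F(i)$ is contractible, then $\int F\to I$ is a homotopy equivalence.
\item[(ii)] Let $I$ be the face poset of a finite-dimensional polytopal complex, and let $F'\subseteq F$ be diagrams of $G$-posets on $I$. Then
\[
\cd_G\big(\textstyle\int F,\int F'\big)\leq\max_{i\in I}\big(\dim i+\cd_G(F(i),F'(i))\big).
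\]
\end{itemize}
\end{lemma}

\begin{proof}
By Thomason's theorem \cite{Tho}, $\int F$ is naturally homotopy equivalent to the homotopy colimit of $F$. This gives (i). In (ii), the homotopy colimit is glued from the products of the polytopes $i$ with the complexes $F(i)$. Filtering by $\dim i$ gives a spectral sequence with $E_1^{p,q}=\prod_{\dim i=p}H^q_G(F(i),F'(i);V)$.
\end{proof}

\subsection{Cells and handles}
The next two lemmas are relative forms of arguments of Wall \cite{Wall1,Wall2} and Stallings \cite{Sta}.

\begin{lemma}\label{lem:wall}
Let $(W,T)$ be a pair of countable CW complexes with $W$ connected, and let $n\geq3$. Suppose that $H^k(W,T;V)=0$ for all $k>n$ and all local systems $V$ on $W$. Then $W$ is obtained from $T$, up to homotopy, by attaching countably many cells of dimension at most $n$.
\end{lemma}

\begin{proof}
Attach countably many cells of dimension less than $n$ to $T$ to obtain an $(n-1)$-connected map $T'\to W$. It is an isomorphism on fundamental groups. The relative chain complex of the universal covers has no homology below degree $n$ and has projective dimension at most $n$. So its homology is a single countable projective module, in degree $n$.

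Wedging $T'$ with countably many trivially mapped $(n-1)$-spheres makes this module free, by Eilenberg's swindle. By the Hurewicz theorem we can attach $n$-cells along a basis. The resulting map to $W$ is a homotopy equivalence.
\end{proof}

\begin{lemma}\label{lem:handles}
Let $f\colon T\to W$ be a map of smooth manifolds with $\dim T=2n-1$, covered by a stable isomorphism of tangent bundles. Suppose that $W$ is obtained from $T$, up to homotopy, by attaching countably many cells of dimension at most $n$. Then $T$ is the boundary of a smooth $2n$-manifold over which $f$ extends to a homotopy equivalence with $W$, together with the stable isomorphism.
\end{lemma}

\begin{proof}
Enumerate the cells so that each is attached to $T$ and earlier cells. Start with $T\times[0,1]$, and attach one handle and then a collar for each cell, always on the outer boundary.

At each stage the manifold is built from its outer boundary by dual handles of index at least $n$. So the attaching map of the next $k$-cell, where $k\leq n$, can be moved into the outer boundary. It can be embedded there because $2(k-1)<2n-1$.

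The cell gives a null-homotopy of this sphere in $W$. With the stable isomorphism, this gives a stable trivialization of its normal bundle. That bundle has rank $2n-k>k-1$, so the stable trivialization comes from an actual one. If we attach the handle with this framing, both the map and the stable isomorphism extend over it \cite[Chapter 1]{Wall2}. The increasing union is the required manifold.
\end{proof}

\subsection{An obstruction of Borsuk--Ulam type}
Let $G$ be a countable group with a proper left-invariant metric. Let $B$ be a compact connected ANR and $\rho\colon\pi_1B\to G$ a homomorphism. Fix a compact set $C\subseteq\widetilde B$ whose translates cover $\widetilde B$. The \emph{coarse distance} $d(z,z')$ is the least distance between $\rho(\gamma)$ and $\rho(\gamma')$, where $z\in\gamma C$ and $z'\in\gamma'C$. It is invariant under deck transformations and bounded on compact sets. It satisfies the triangle inequality up to an additive constant.

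\begin{definition}\label{def:wide}
We call $\rho$ \emph{$n$-wide} if for every $r$ there is a continuous map $\psi\colon D^n\to\widetilde B$ with $d(\psi(u),\psi(-u))>r$ for all $u\in\partial D^n$.
\end{definition}

The following is a form of the obstruction in \cite{BKK}.

\begin{lemma}\label{lem:BU}
If $G$ is torsion-free and receives an $n$-wide homomorphism, then $\actdim G\geq n$.
\end{lemma}

\begin{proof}
Let $G$ act properly, hence freely, on a contractible $m$-manifold $Y$. We may assume that $Y$ has no boundary. Since $Y/G$ is a $K(G,1)$, there is a $\rho$-equivariant map $f\colon\widetilde B\to Y$. Only finitely many translates of $f(C)$ meet $f(C)$. So there is $r$ such that $f(z)\neq f(z')$ whenever $d(z,z')>r$. For $\psi$ as in Definition \ref{def:wide}, the map $u\mapsto(f\psi(u),f\psi(-u))$ sends $S^{n-1}$ to $Y^2\setminus\Delta$. It commutes with the antipodal map and the exchange of factors.

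Let $Q$ be the quotient of $Y^2\setminus\Delta$ by the exchange, and let $w\in H^1(Q;\Z/2)$ be the class of this double cover. The map above shows that $w^{n-1}\neq0$. On the other hand, $Y^2\setminus\Delta$ has the homology of $S^{m-1}$. By the Gysin sequence, multiplication by $w$ is injective on $H^k(Q;\Z/2)$ for $k\geq m$. Since $Q$ is a finite-dimensional manifold, these groups vanish. Hence $n-1<m$.
\end{proof}

\end{document}
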